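\documentclass{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\bk}{\Bbbk}
\newcommand{\bbX}{\mathbb{X}}
\newcommand{\bbV}{\mathbb{V}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\sfH}{\mathsf{H}}
\newcommand{\sfI}{\mathsf{I}}
\newcommand{\sfK}{\mathsf{K}}
\newcommand{\sfM}{\mathsf{M}}
\newcommand{\sfN}{\mathsf{N}}
\newcommand{\sfP}{\mathsf{P}}
\newcommand{\Rep}{\mathsf{Rep}}
\newcommand{\Lat}{\mathsf{Lat}}
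\newcommand{\DBS}{\mathsf{D}_{\mathrm{BS}}}
\newcommand{\Waff}{W_{\mathrm{aff}}}
\newcommand{\Saff}{S_{\mathrm{aff}}}
\newcommand{\oC}{\overline{C}_{\Z}}
\newcommand{\ula}{\underline{\lambda}}
\newcommand{\umu}{\underline{\mu}}
\newcommand{\simto}{\xrightarrow{\sim}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\Wh}{Wh}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\title{Hecke action on all blocks, in all characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the singular affine Hecke $2$-category acts on the blocks of representations of a reductive group in characteristic $p$, in a way that extends the translation functors. There is no restriction on $p$ or on the blocks, and the action is defined over $\Zp$. This proves the variant for all primes of a conjecture of Riche and Williamson. The case of the principal block, for $p$ larger than the Coxeter number, is due to Bezrukavnikov--Riche and to Ciappara. We also determine, for all $p$, the morphisms between products of translation bimodules.
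\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Translation functors and the Hecke category}

Let $p$ be a prime, and let $G$ be a split connected reductive group scheme over $\Zp$ with simply connected derived subgroup. Let $\bk$ be either $\Zp$ or a field of characteristic $p$. The linkage principle cuts the category $\Rep(G_\bk)$ of $G_\bk$-modules of finite type into ``blocks'' $\Rep_\lambda(G_\bk)$, indexed by the set $\oC$ of weights in the closure of the fundamental alcove. These blocks are related by the translation functors $T_\lambda^\mu$.

For $p$ larger than the Coxeter number $h$, Riche and Williamson~\cite{rw} conjectured that wall-crossing functors define an action on the principal block of the Hecke category $\DBS$ of the affine Weyl group $(\Waff,\Saff)$, and they proved this for $\mathrm{GL}_n$. Bezrukavnikov and Riche~\cite{br} proved the conjecture by constructing a monoidal functor from $\DBS$ to completed Harish-Chandra bimodules, whose image was later determined by Losev~\cite{losev}. Ciappara~\cite{ciappara} gave another proof using Smith--Treumann theory. These results all assume that $p>h$.

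If $p<h$ there is no regular block. Riche and Williamson point out in the first footnote of~\cite{rw} that their conjectures have a variant for every $p$, involving singular Hecke categories. For $\mathrm{GL}_n$, Elias and Losev~\cite{el} relate all blocks to singular Soergel calculus by means of Kac--Moody actions. For general $G$, tilting modules are described in all blocks and all characteristics in~\cite{rw-smith}. To our knowledge that description has been compared with translation functors only for $p>h$, in~\cite{ciappara}. In this paper we construct the action in general.

The $2$-category $\sfH$ which acts is defined in~\S\ref{ss:H}. Its objects are the subsets $I \subset \Saff$ generating a finite group $W_I$. Its $1$-morphisms are generated by \emph{words} $(I_0,\dots,I_n)$ in which consecutive terms are nested. Singular Soergel bimodules~\cite{williamson,abe4} are defined only away from the torsion primes of the groups $W_I$. There $\sfH$ is their $2$-category, for a faithful action of $\Waff$ on a power series ring $R$ over $\Zp$ (Proposition~\ref{prop:bimodules}). The definition of $\sfH$ also makes sense at torsion primes. For $\lambda \in \oC$, let $I_\lambda$ be the set of simple reflections fixing $\lambda$.

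\begin{thm}\label{thm:main}
Let $p$ be any prime. There are $\Zp$-linear functors
\[
\sfH(I_\lambda,I_\mu) \to \bigl\{ \text{exact $\bk$-linear functors } \Rep_\lambda(G_\bk) \to \Rep_\mu(G_\bk) \bigr\} \qquad (\lambda,\mu \in \oC)
\]
which form a $2$-functor and have the following properties.
\begin{enumerate}
\item The word $(I_\lambda, I_\lambda \cap I_\mu, I_\mu)$ acts by a functor isomorphic to $T_\lambda^\mu$.
\item Every $1$-morphism preserves modules with a Weyl filtration and modules with a good filtration, hence tilting modules.
\end{enumerate}
\end{thm}

For the principal block this gives back the conjecture of~\cite{rw}. It also shows that all dot and trivalent morphisms act by adjunction morphisms (Corollary~\ref{cor:principal}); the trivalent morphisms are not identified in~\cite{br}.

Our second result extends the bimodule form of the main theorem of~\cite{br} to all primes and to singular weights. To a sequence $\ula=(\lambda_0,\dots,\lambda_n)$ in $\oC$ we attach the word $\bI(\ula)=(I_{\lambda_0}, I_{\lambda_0} \cap I_{\lambda_1}, I_{\lambda_1}, \dots, I_{\lambda_n})$. We also attach to it the completed Harish-Chandra bimodule $\sfP_{\ula}$ over $\Zp$ which realizes $T_{\lambda_{n-1}}^{\lambda_n} \cdots T_{\lambda_0}^{\lambda_1}$; see~\S\ref{ss:bimodules}.

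\begin{thm}\label{thm:HC}
Let $p$ be any prime, and assume that the center of $G$ is smooth. For sequences $\ula,\umu$ with the same first term and the same last term there are isomorphisms
\[
\Hom_{\sfH}\bigl(\bI(\ula),\bI(\umu)\bigr) \cong \Hom\bigl(\sfP_{\ula},\sfP_{\umu}\bigr),
\]
compatible with composition and with tensor products of bimodules.
\end{thm}

\begin{rmk}
\begin{enumerate}
\item The assumptions on $G$ exclude no root system and no prime. Any split reductive group is the quotient by a central torus of a group with simply connected derived subgroup, and its blocks are among those of the latter. So Theorem~\ref{thm:main} applies to it too. One can further enlarge the center so that it becomes a torus.
\item Theorem~\ref{thm:main} covers words passing through faces of the alcove that contain no weight. For small $p$ this is the case of most faces: in type $E_8$ with $p=2$, the set $\oC$ consists of three vertices. Theorem~\ref{thm:HC} concerns only the words $\bI(\ula)$. We do not prove that the other words come from Harish-Chandra bimodules.
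\end{enumerate}
\end{rmk}

\subsection{Localization for category \texorpdfstring{$\cO$}{O}}

The proof in~\cite{br} uses a Kostant section and regular weights, which are not available for small $p$. We work instead with a category $\cO$ of $(\fg,B)$-modules deformed over $R=\Zp[[\ft]]$. The advantage of $\Zp$ is that the affine roots $h_\alpha+np$ are pairwise coprime in $R$. At a prime ideal of height one, either all Verma flags split or we are in a classical subgeneric situation in characteristic $0$.

We prove in Theorem~\ref{thm:localization} that Whittaker coinvariants identify the modules with a Verma flag with certain lattices on the moment graph of $\Waff$. We then show that translation functors become pullback and pushforward functors (Proposition~\ref{prop:translation}). Since $\sfH$ acts on lattices by definition, it acts on $\cO$.

The method of deformation and localization in height one is due to Soergel~\cite{soergel} and Andersen--Jantzen--Soergel~\cite{ajs}. Theorem~\ref{thm:localization} is modelled on Fiebig's theorem~\cite{fiebig} for Kac--Moody algebras in characteristic $0$. The use of Whittaker functors in this context goes back to~\cite{backelin,bf}. Filtrations indexed by alcoves appear in Abe's action on $G_1T$-modules~\cite{abe2}, and categories similar to $\cO$ are studied in~\cite{losev,situ}.

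\subsection{From category \texorpdfstring{$\cO$}{O} to \texorpdfstring{$G$}{G}-modules}

It remains to prove that the action preserves $\Rep(G) \subset \cO$. This is not obvious for words that do not come from translation functors. We characterize $G$-modules by the vanishing of extensions from a class of lattices defined in terms of the Levi subgroups of semisimple rank one. For these subgroups every face of the alcove contains a weight, even if $p=2$. A local computation shows that this class of lattices is stable under $\sfH$, and we conclude by adjunction.

\subsection{Contents}

Section~\ref{sec:Hecke} introduces lattices and the $2$-category $\sfH$. Section~\ref{sec:O} proves the localization theorem, and Section~\ref{sec:translation} identifies the translation functors. Theorem~\ref{thm:main} is proved in Section~\ref{sec:action} and Theorem~\ref{thm:HC} in Section~\ref{sec:HC}. The main notation is listed in Appendix~\ref{sec:index}.

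%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The singular Hecke category and lattices}\label{sec:Hecke}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section we define $\sfH$ as a $2$-category of functors between categories of lattices. We use structure algebras of moment graphs in place of rings of invariants, because they remain well behaved at torsion primes.

\subsection{The affine Weyl group and its \texorpdfstring{$p$}{p}-adic realization}\label{ss:notation}

Fix a split maximal torus $T$ and a Borel subgroup $B \supset T$. Let $U$ and $U^-$ be the unipotent radicals of $B$ and of the opposite Borel subgroup, and let $\fg,\fb,\ft,\fn,\fn^-$ be the corresponding Lie algebras. Let $\Phi \subset \bbX=X^*(T)$ be the root system and $W$ the Weyl group. The positive roots are those of $B$, which is opposite to the convention of~\cite{br,jantzen}. Let $h_\alpha \in \ft$ be the differential of $\alpha^\vee$. Fix $\rho \in \bbX$ with $\langle \rho,\alpha^\vee \rangle=1$ for all simple roots $\alpha$.

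The group $\Waff=W \ltimes p\Z\Phi$ acts on $\bbX \otimes \mathbb{R}$ by the dot action $\bullet$. Its fundamental alcove $C$ is defined by $0<\langle \xi+\rho,\alpha^\vee \rangle<p$ for all $\alpha>0$.

Let $R$ be the completion of $\Sym(\ft)$ at the ideal $(p,\ft)$, and let $Q$ be its fraction field. The group $\Waff$ acts faithfully on $R$: the action of $W$ is the natural one, and translation by $p\gamma$ sends $x \in \ft$ to $x+p\gamma(x)$. An \emph{affine root} is a function $\xi \mapsto \langle \xi+\rho,\alpha^\vee \rangle - np$ with $\alpha \in \Phi$ and $n \in \Z$. We identify it with
\[
h_\alpha+np \in R.
\]
This identification is $\Waff$-equivariant. For a reflection $t \in \Waff$, let $a_t$ be the affine root with $\alpha>0$ that vanishes on the hyperplane of $t$. For $s \in \Saff$, let $b_s=\pm a_s$ be the one that is positive on $C$.

The ring $R$ is regular local, and each $h_\alpha$ is part of a basis of $\ft$. Hence the $a_t$ are pairwise non-associate prime elements, and $R/(a_t)$ has characteristic $0$. Note also that $t$ acts trivially on $R/(a_t)$. The letter $\fp$ will always denote a prime ideal of $R$ of height one. We will often use that $M=\bigcap_\fp M_\fp$ for a free $R$-module $M$.

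The letters $I,J,K$ will denote subsets of $\Saff$ generating finite subgroups. We identify $\cF_I=\Waff/W_I$ with the set of facets of type $I$, and denote its base point by $o$. We write $tc<c$ if $a_t$ is positive on the facet $c$. These relations generate a partial order on $\cF_I$, since passing from $tc$ to $c$ moves each point by a positive multiple of a positive root. For $\lambda \in \oC$ we also identify $\cF_{I_\lambda}$ with $\Waff \bullet \lambda \subset \bbX$.

\subsection{Structure algebras}\label{ss:structure}

Let $A$ be $R$ or one of the rings $R_\fp$. For a subset $\Omega$ of $\cF_I$ or of $\bbX$, set
\[
\cZ_A(\Omega)=\{ z : \Omega \to A \mid z(c) - z(tc) \in a_tA \text{ whenever } c,tc \in \Omega \},
\]
and let $\cZ_I=\cZ_R(\cF_I)$. The group $\Waff$ acts on $\cZ_I$ by $(wz)(c)=w(z(w^{-1}c))$. The \emph{$\fp$-classes} are the sets $\{c,tc\}$ if $\fp=(a_t)$, and the singletons if $\fp$ is not of this form. The algebra $\cZ_{R_\fp}(\cF_I)$ is the product of the algebras attached to the $\fp$-classes.

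For $s \in \Saff$ and $z : \Waff \to Q$, set $(D_sz)(w)=(z(w)-z(ws))/w(b_s)$. These operators commute with $\Waff$. Kostant and Kumar~\cite{kk} (see also~\cite[\S 11.1]{kumar}) construct equivariant Schubert classes, whose values are integral polynomials in the simple roots. Sending the simple roots to the $b_s$ and adjusting signs, we obtain elements $\sigma_v \in \cZ_\varnothing$ for $v \in \Waff$ with the following properties. The function $\sigma_v$ is supported on the elements above $v$ in the Bruhat order, we have $\sigma_v(v)=\pm\prod_{\ell(tv)<\ell(v)} a_t$, and
\begin{equation}\label{eqn:Demazure}
\sigma_1=1, \qquad D_s\sigma_v=\begin{cases} \sigma_{vs} & \text{if } \ell(vs)<\ell(v), \\ 0 & \text{otherwise.} \end{cases}
\end{equation}

Let $I \subset J$, and let $\pi : \cF_I \to \cF_J$ be the projection. Let $W_J^I$ be the set of $v \in W_J$ that are minimal in $vW_I$. For $c \in \cF_I$, let $\eu(c)$ be the product of the affine roots that vanish on $\pi(c)$ and are positive on $c$. Then $\eu(wc)=w(\eu(c))$. We will also use the partial product
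\[
\epsilon(c)=\prod_{t \,:\, t\pi(c)=\pi(c),\ tc<c} a_t .
\]

\begin{lem}\label{lem:basis}
\begin{enumerate}
\item For $d \in \cF_J$, the $A$-module $\cZ_A(\pi^{-1}d)$ has a basis $(\zeta_c)_{c \in \pi^{-1}d}$ such that $\zeta_c(c)=\epsilon(c)$, and $\zeta_c(c')=0$ unless $c' \geq c$.
\item Let $(z_v)_{v \in W_J}$ be any family in $\cZ_\varnothing$ satisfying~\eqref{eqn:Demazure} for $s \in J$. Then $(z_v)_{v \in W_J^I}$ restricts to a basis of each $\cZ_A(\pi^{-1}d)$, and it is a basis of $\cZ_A(\cF_I)$ over $\cZ_A(\cF_J)$.
\item The formula $\mathrm{tr}(z)(d)=\sum_{c \in \pi^{-1}d} z(c)/\eu(c)$ defines a map $\mathrm{tr} : \cZ_I \to \cZ_J$, and the pairing $\mathrm{tr}(zz')$ is perfect.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $z \in \cZ_A(W_J/W_I)$, and let $v \in W_J^I$ be of minimal length with $z(v) \neq 0$. Then $z(v)$ is divisible by each $a_t$ with $\ell(tv)<\ell(v)$, hence by $\sigma_v(v)$. By induction, the $\sigma_v$ with $v \in W_J^I$ restrict to a basis of $\cZ_A(W_J/W_I)$.

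Now write $d=uW_J$, choosing $u$ so that every $a_t$ vanishing on $d$ is negative on $u \bullet C$. For $w \in W_J$, such an $a_t$ is positive on $uw \bullet C$ exactly when its hyperplane separates this alcove from $u \bullet C$. If $w \in W_J^I$, none of the separating hyperplanes contains the facet $uwW_I$. So the functions $\pm u\sigma_v$ have the required properties.

(2) By~\eqref{eqn:Demazure} we have $z_v \in \cZ_I$ for $v \in W_J^I$. For a reduced expression $v'=s_1 \cdots s_k$, set $D_{v'}=D_{s_1} \cdots D_{s_k}$. The coefficient of $\sigma_{v'}$ in an element $z \in \cZ_A(W_J/W_I)$ is $(D_{v'}z)(1)$. For $z=u^{-1}z_v$ it equals $u^{-1}((D_{v'}z_v)(u))$. This is $1$ if $v'=v$, and $0$ for all other $v'$ with $\ell(v') \geq \ell(v)$. The first claim follows.

Hence any $z \in \cZ_A(\cF_I)$ can be written uniquely as $\sum y_vz_v$ with $y_v : \cF_J \to A$. Suppose that $td \neq d$. The matrices $(z_v(c))$ and $(z_v(tc))$, for $c \in \pi^{-1}d$, are congruent modulo $a_t$. The determinant $\pm\prod \epsilon(c)$ of the first one is prime to $a_t$. So $y_v(d) \equiv y_v(td)$ modulo $a_t$.

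(3) It suffices to check that $\mathrm{tr}(z)$ is integral and satisfies the congruences, and that the pairing is perfect on each fiber $\pi^{-1}d$. This can be done over each $R_\fp$, and only the case $\fp=(a_t)$ needs an argument. If $td \neq d$, the $\eu(c)$ are units and $\eu(tc) \equiv \eu(c)$, which gives all the claims.

Suppose that $td=d$. If $tc=c$, then $\eu(c)$ is a unit. Otherwise $\eu(c)=a_tx$ and $\eu(tc)=-a_t\,t(x)$, where $x$ is a unit and $t(x) \equiv x$. So the contribution of $\{c,tc\}$ to the trace is integral. In the basis $(1,1),(a_t,0)$ its Gram matrix is $\left(\begin{smallmatrix} * & 1/x \\ 1/x & a_t/x \end{smallmatrix}\right)$, which is invertible.
\end{proof}

\subsection{Lattices}\label{ss:lattices}

A \emph{lattice} on $\cF_I$ is a free $R$-module $M$ of finite rank together with a decomposition
\[
Q \otimes_R M=\bigoplus_{c \in \cF_I} M^c,
\]
such that each $M_\fp$ is stable under $\cZ_{R_\fp}(\cF_I)$. In particular $M$ is a $\cZ_I$-module. Morphisms are the $R$-linear maps that respect the decompositions. We denote this category by $\Lat_I$, and by $R_c$ the lattice $R$ placed at $c$.

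The module $M_\fp$ is the direct sum of its parts supported on the $\fp$-classes. A part supported on two points $c,tc$ is the fiber product of its two projections over a common quotient killed by $a_t$. Choosing adapted bases, we obtain:
\begin{equation}\label{eqn:local}
\text{$M_\fp$ is a sum of modules $\cZ_{R_\fp}(\Omega)$, with each $\Omega$ contained in a $\fp$-class.}
\end{equation}

Let $I \subset J$. The functor $\pi_* : \Lat_I \to \Lat_J$ keeps the module and coarsens the decomposition. In the other direction we set $\pi^*M=\cZ_I \otimes_{\cZ_J} M$. By Lemma~\ref{lem:basis}(2) this is a lattice with $(\pi^*M)^c=M^{\pi(c)}$, and $(\pi^*M)_\fp$ is generated over $\cZ_{R_\fp}(\cF_I)$ by the diagonal image of $M_\fp$. By Lemma~\ref{lem:basis}(3), $\pi^*$ is both left and right adjoint to $\pi_*$. After tensoring with $Q$, the four adjunction morphisms have matrix entries
\begin{equation}\label{eqn:adjunctions}
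1, \qquad \delta_{c,c'}, \qquad \eu(c)^{-1}, \qquad \eu(c)\,\delta_{c,c'}.
\end{equation}

\subsection{The \texorpdfstring{$2$-category $\sfH$}{2-category H}}\label{ss:H}

A word $\bI=(I_0,\dots,I_n)$ determines a composite $\Theta_\bI : \Lat_{I_0} \to \Lat_{I_n}$ of functors $\pi_*$ and $\pi^*$. A \emph{gallery} of type $\bI$ is a sequence $\gamma=(c_0,\dots,c_n)$ with $c_i \in \cF_{I_i}$, in which consecutive cosets are nested. The space $(\Theta_\bI M)^c$ is the sum of the $M^{c_0}$ over the galleries ending at $c$. In particular, $\Theta_\bI R_c$ is a module of functions on the galleries starting at $c$. It is spanned by the functions $\gamma \mapsto z_1(c_1) \cdots z_n(c_n)$ with $z_i \in \cZ_{I_i}$. So any $w \in \Waff$ maps $\Theta_\bI R_c$ semilinearly onto $\Theta_\bI R_{wc}$.

Let $\bI,\bJ$ be words with the same ends. Every lattice contains a sum of lattices $R_c$ with torsion quotient. Hence a natural transformation $\theta : \Theta_\bI \to \Theta_\bJ$ is given on all lattices by a single \emph{kernel} $\theta(\gamma',\gamma) \in Q$, indexed by pairs of galleries with the same ends. We call $\theta$ \emph{equivariant} if $\theta(w\gamma',w\gamma)=w(\theta(\gamma',\gamma))$ for all $w \in \Waff$. This condition is stable under both compositions.

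We define $\sfH(I,J)$ as the additive Karoubian envelope of the category whose objects are the words from $I$ to $J$ and whose morphisms are the equivariant natural transformations. These categories form a $2$-category $\sfH$. By~\eqref{eqn:adjunctions}, each word is biadjoint in $\sfH$ to the reversed word.

\begin{lem}\label{lem:evaluation}
Evaluation at $R_o$ identifies $\Hom_\sfH(\bI,\bJ)$ with the set of $W_{I_0}$-equivariant morphisms of lattices $\Theta_\bI R_o \to \Theta_\bJ R_o$.
\end{lem}

\begin{proof}
Such a morphism extends uniquely to an equivariant kernel $\theta$, and $\theta$ maps $\Theta_\bI R_c$ into $\Theta_\bJ R_c$ for all $c$. We must show that it maps $\Theta_\bI M$ into $\Theta_\bJ M$ for all $M$. By~\eqref{eqn:local} we may assume that $M=\cZ_R(\{c,tc\})$ with $tc \neq c$. By equivariance, it is then enough to prove that for any word $\bI$
\begin{equation}\label{eqn:edge}
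\Theta_\bI M=\{ (m,m') \in \Theta_\bI R_c \oplus \Theta_\bI R_{tc} \mid m'-t(m) \in a_t\Theta_\bI R_{tc} \}.
\end{equation}

For $z \in \cZ_I$, the function $y=(z-tz)/a_t$ has values in $R$. It satisfies the congruences for $t' \neq t$ because $a_{t'}$ is prime to $a_t$. It satisfies those for $t$ because $ty=y$. So $tz \equiv z$ modulo $a_t\cZ_I$. Applying this to the spanning functions above, we see that the left side of~\eqref{eqn:edge} is contained in the right side. It also contains $0 \oplus a_t\Theta_\bI R_{tc}$ and surjects onto $\Theta_\bI R_c$, so the two sides are equal.
\end{proof}

We now compare $\sfH$ with singular Soergel bimodules. Set $R^I=R^{W_I}$. Let $\mathrm{BS}(\bI)$ be the singular Bott--Samelson $(R^{I_0},R^{I_n})$-bimodule, obtained from $R^{I_0}$ by successive restrictions and extensions of scalars on the right. Let $\partial_w$ be the Demazure operators on $R$, and let $w_I$ be the longest element of $W_I$.

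\begin{prop}\label{prop:bimodules}
Assume that $1 \in \partial_{w_I}(R)$ for each term $I$ of $\bI$ and $\bJ$. Then $\Theta_\bI=(-) \otimes_{R^{I_0}} \mathrm{BS}(\bI)$, and $\Hom_\sfH(\bI,\bJ)$ is the set of all bimodule morphisms $\mathrm{BS}(\bI) \to \mathrm{BS}(\bJ)$.
\end{prop}

\begin{proof}
The map $x \mapsto (wW_I \mapsto w(x))$ identifies $R^I$ with the $\Waff$-invariants in $\cZ_I$. For $I=\varnothing$ it carries $\partial_s$ to $D_s$. If $\partial_{w_J}(x)=1$, Lemma~\ref{lem:basis}(2) applies to $z_v=\partial_{v^{-1}w_J}(x)$. Taking invariants shows that the $z_v$ with $v \in W_J^I$ also form a basis of $R^I$ over $R^J$. Hence $\cZ_I=\cZ_J \otimes_{R^J} R^I$, which proves the first claim.

In particular $\Theta_\bI R_o=R \otimes_{R^{I_0}} \mathrm{BS}(\bI)$. Its $W_{I_0}$-invariants are $\mathrm{BS}(\bI)$, since this module is free over $R^{I_0}$. The homomorphisms $w : R^{I_n} \to Q$ for $w \in \Waff/W_{I_n}$ are pairwise distinct, by faithfulness and Galois theory. So an $R$-linear map respects the decompositions if and only if it is right $R^{I_n}$-linear. We conclude by Lemma~\ref{lem:evaluation}.
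\end{proof}

\subsection{Lattices with a flag}\label{ss:flags}

A total order $\preceq$ on $\cF_I$ is \emph{admissible} if it refines $\leq$. Given such an order, let $\gr_cM$ be the image in $M^c$ of $M \cap \bigoplus_{c' \succeq c} M^{c'}$. We say that $M$ \emph{has a flag} if all the $\gr_cM$ are free. These lattices form a full subcategory $\Lat_I^\Delta$. A sequence $M' \to M \to M''$ in $\Lat_I^\Delta$ with zero composite is called \emph{exact} if each $\gr_c$ makes it a short exact sequence.

\begin{lem}\label{lem:flags}
\begin{enumerate}
\item The category $\Lat^\Delta_I$ and the functors $\gr_c$ on it do not depend on the admissible order.
\item The functors $\pi_*$ and $\pi^*$ preserve flags and exact sequences. Moreover $\gr_c\pi^*M=\epsilon(c)\gr_{\pi(c)}M$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) On the finite support of $M$, one passes from one admissible order to another by exchanging neighbours $c,c'$ that are not related by a reflection. The subquotient of $M$ supported on $\{c,c'\}$ is free. It is the direct sum of its two components at every $\fp$, hence also over $R$. So the exchange changes neither $\gr_cM$ nor $\gr_{c'}M$.

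(2) If $tc<c$, then $t\pi(c) \leq \pi(c)$. So we obtain an admissible order on $\cF_I$ by ordering first $\cF_J$ and then each fiber. Then $\gr_d\pi_*M$ is naturally filtered by the $\gr_cM$ with $c \in \pi^{-1}d$. By Lemma~\ref{lem:basis}(2), $\pi^*M$ is naturally filtered by the modules $\cZ_R(\pi^{-1}d) \otimes_R \gr_dM$. Lemma~\ref{lem:basis}(1) now gives the formula for $\gr_c\pi^*M$, and the claims follow.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Localization for the deformed category \texorpdfstring{$\cO$}{O}}\label{sec:O}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section we identify lattices with a flag with $(\fg,B)$-modules over $R$ that have a Verma flag.

\subsection{Deformed \texorpdfstring{$(\fg,B)$}{(g,B)}-modules}\label{ss:O}

Let $A$ be a commutative Noetherian $R$-algebra, and let $\tau$ be the composite $\fb \to \ft \to R \to A$. The objects of $\cO(A)$ are the finitely generated $A \otimes \cU\fg$-modules with a compatible $A$-linear action of $B$, such that each $x \in \fb$ acts by the differential of the $B$-action plus $\tau(x)$. We set $\cO=\cO(R)$. Restriction from $G$ to $B$ is fully faithful. So $\Rep(G)$ is a full subcategory of $\cO$, on which $R$ acts through $R/\ft R=\Zp$.

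For a $B$-module $E$ over $\Zp$, set $\sfI_A(E)=\cU\fg \otimes_{\cU\fb} (E \otimes A)$, where $\fb$ acts on $A$ by $\tau$. This functor is left adjoint to the forgetful functor. The Verma modules are the $\Delta_A(\nu)=\sfI_A(\nu)$ for $\nu \in \bbX$. We omit $A$ when $A=R$. Let $\cO^\Delta(A)$ be the category of modules with a finite filtration by Verma modules.

If we drop finite generation, $\sfI$ and the forgetful functor form an adjoint pair of exact functors between locally Noetherian categories. Hence, for $E$ of finite type,
\begin{equation}\label{eqn:Ext}
\Ext^i_\cO(\sfI(E),N)=\Ext^i_B(E,N).
\end{equation}

Let $\cO^{\leq m}(A)$ consist of the modules all of whose weights $\nu'$ satisfy $\langle \nu',2\rho^\vee \rangle \leq m$, where $2\rho^\vee$ is the sum of the positive coroots. For $\nu$ satisfying this bound, let $E$ be the quotient of $\mathrm{Dist}(U) \otimes \nu$ by the weight spaces that violate it, and set $P_\nu^m=\sfI(E)$. This module has a Verma flag. For every $A$ we have
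\begin{equation}\label{eqn:projective}
\Hom(A \otimes_R P_\nu^m,N)=N_\nu \qquad \text{for } N \in \cO^{\leq m}(A).
\end{equation}
So $A \otimes_R P_\nu^m$ is projective in $\cO^{\leq m}(A)$, and every object of $\cO$ is a quotient of a finite sum of modules $P_\nu^m$.

\begin{lem}\label{lem:generic}
Let $A=Q$, or let $A=R_\fp$ with $\fp$ not of the form $(a_t)$. Then every object of $\cO^\Delta(A)$ is a direct sum of Verma modules, and there are no nonzero morphisms between distinct Verma modules.
\end{lem}

\begin{proof}
Consider the morphism of $B$-modules $\Delta_A(\nu) \to \Ind_T^B(\nu \otimes A)$ induced by the projection to the highest weight space. In weight $\nu-\gamma$ it is given by the Shapovalov pairing between $\cU\fn^-$ and $\mathrm{Dist}(U)$. Its determinant is
\[
\pm\prod_{\alpha>0}\prod_{j \geq 1} \bigl( h_\alpha+\langle \nu+\rho,\alpha^\vee \rangle-j \bigr)^{\mathrm{P}(\gamma-j\alpha)},
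\]
where $\mathrm{P}$ is Kostant's partition function. Up to a scalar this is Shapovalov's formula~\cite[\S 5.8]{humphreys}. In PBW bases, the leading term of the determinant is the product of those of the diagonal entries~\cite[\S 5.9]{humphreys}. Since we use divided powers in $\mathrm{Dist}(U)$, these are monomials in the $h_\alpha$ with coefficient $\pm1$. So the scalar is $\pm1$.

Each factor is a unit of $R$ or one of the $a_t$. Hence our morphism is an isomorphism over $A$. It follows that $\Hom_B(\nu',\Delta_A(\nu))=0$ for $\nu' \neq \nu$, and that $\Ext^1_B(\nu',\Delta_A(\nu))=0$ for all $\nu'$.
\end{proof}

Note that the lemma applies to $\fp=(p)$.

\subsection{Whittaker coinvariants}\label{ss:V}

Choose generators $f_\alpha$ of the root spaces $\fg_{-\alpha}$, for $\alpha>0$. Let $\psi : \fn^- \to \Zp$ be the character sending $f_\alpha$ to $1$ if $\alpha$ is simple and to $0$ otherwise. For a $\fg$-module $N$, set
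\[
\bbV N=N \big/ \textstyle\sum_{x \in \fn^-} (x-\psi(x))N .
\]
This functor commutes with base change, and $\bbV\Delta_A(\nu)=A$. It is exact on $\cO^\Delta(A)$, whose objects are free over $A \otimes \cU\fn^-$. For $N \in \cO^\Delta$, Lemma~\ref{lem:generic} gives a canonical decomposition of $Q \otimes_R N$ indexed by $\bbX$, hence also one of $Q \otimes_R \bbV N$.

\begin{thm}\label{thm:localization}
The functor $\bbV$ induces an equivalence
\[
\cO^\Delta \simto \bigoplus_{\lambda \in \oC} \Lat^\Delta_{I_\lambda}
\]
which preserves and reflects exact sequences.
\end{thm}

We prove this in~\S\ref{ss:proof-localization}, after showing that $\bbV$ is faithful over any field.

\subsection{Singular vectors}

We extend $\psi$ by zero on $\fb$. The next lemma also follows from the finiteness of the number of nilpotent coadjoint orbits, which is known by a classification completed in~\cite{xue}. We give a uniform proof.

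\begin{lem}\label{lem:dense}
Over any algebraically closed field, the orbit $B\psi$ is dense in $(\fg/\fb)^*$.
\end{lem}

\begin{proof}
Grade $\fg^*$ by the height of weights, so that $(\fg/\fb)^*=\fg^*_{>0}$ and $\psi \in \fg^*_1$. Let $d=\dim U$ and $r=\dim\fg_1^*$. Let $\Omega \subset \fg^*_{>0}$ be the $B$-stable open set where all $r$ coordinates of height $1$ are nonzero. Only the identity of $W$ keeps all simple roots positive. By the Bruhat decomposition we deduce:
\begin{equation}\label{eqn:unique-Borel}
\text{if $\chi \in \Omega$ and $g\chi \in \fg^*_{>0}$, then $g \in B$.}
\end{equation}
So the closed irreducible cone $\cN=G \cdot \fg^*_{>0}$ has dimension $2d$, and the stabilizer of $\psi$ in $U^-$ is finite.

Next, $\cN \cap \fg^*_{\leq 0}=\fg^*_{<0}$. Indeed, the component $\xi \in \ft^*$ of an element of the left side is a limit of $T$-conjugates, so it lies in $\cN$. The Borel subgroups on whose Lie algebra $\xi$ vanishes form a nonempty complete $T$-variety. One of them therefore contains $T$, and $\xi=0$.

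Consider the projection $q : \cN \cap \fg^*_{\leq 1} \to \fg_1^*$. It commutes with dilations and its zero fiber has dimension $d$, so all its fibers have dimension at most $d$. Since $\fg^*_{\leq 1}$ has codimension $d-r$, each component of the source has dimension at least $d+r$. So each component dominates $\fg_1^*$, and $T \cdot q^{-1}(\psi)$ is dense in the source. The source contains $\fg^*_{<0}$, hence $G \cdot q^{-1}(\psi)$ is dense in $\cN$.

The action $z \cdot \chi=z^2\,(2\rho^\vee)(z)^{-1}\chi$ of $\mathbb{G}_{\mathrm m}$ contracts $q^{-1}(\psi)$ to $\psi$ and normalizes the action of $U^-$. So all stabilizers for the action of $U^-$ on $q^{-1}(\psi)$ are finite. The orbits thus have dimension $d$ and are closed, so they are the irreducible components. Each component is stable under $\mathbb{G}_{\mathrm m}$, hence contains $\psi$. Therefore $q^{-1}(\psi)=U^-\psi$, and $G\psi$ is open in $\cN$. By~\eqref{eqn:unique-Borel}, $B\psi=G\psi \cap \Omega$ is open in $\fg^*_{>0}$.
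\end{proof}

\begin{lem}\label{lem:faithful}
If $A$ is a field, then $\bbV$ is faithful on $\cO^\Delta(A)$.
\end{lem}

\begin{proof}
Let $f : N \to N'$ be nonzero. Consider the first step of a Verma flag of $N'$ that contains the image of $f$, and pass to its top quotient. Since $\bbV$ is exact, this reduces us to the case $N'=\Delta_A(\nu)$.

The image of $f$ then contains a nonzero $B$-eigenvector $u \otimes 1$, where $u \in A \otimes \cU\fn^-$ has some weight $-\sum n_\alpha\alpha$ (sum over the simple roots). The symbol of $u$ is a nonzero $B$-semi-invariant function on $(\fg/\fb)^*$. By Lemma~\ref{lem:dense} it does not vanish at $\psi$. The only PBW monomial of this weight not killed by $\psi$ is $\prod f_\alpha^{n_\alpha}$. So this monomial occurs in $u$, and its coefficient is $\psi(u)$. Thus $\psi(u) \neq 0$ and $\bbV f \neq 0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:localization}}\label{ss:proof-localization}

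Let $A$ be $R$ or one of the $R_\fp$.

\emph{Step 1: $\bbV N$ is a sum of lattices.} Let $N \in \cO^\Delta$. We claim that $N_\fp$ is stable under $\cZ_{R_\fp}(\bbX)$. By Lemma~\ref{lem:generic} we may assume that $\fp=(a_t)$, with $a_t=h_\alpha+np$. Then $R_\fp$ contains $\Qp$. The center of $\cU\fg[1/p]$ acts on $N_\fp$, and it acts on the $\nu$-component by the central character of $\nu+\tau$.

Modulo $\fp$, the point $\tau$ is generic in the hyperplane $a_t=0$. So if $w \bullet (\nu+\tau) \equiv \nu'+\tau$ with $w \in W$, then $w \in \{1,s_\alpha\}$ and $\nu' \in \{\nu,t \bullet \nu\}$. By the Chinese remainder theorem, $N_\fp$ splits along the $\fp$-classes.

Let $\omega$ be a positive definite $W$-invariant quadratic form on $\bbX$, and set $j=\langle \nu+\rho,\alpha^\vee \rangle-np$, so that $t \bullet \nu=\nu-j\alpha$. The values of the Casimir element at $\nu$ and $t \bullet \nu$ differ by
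\[
\omega(\nu+\rho+\tau)-\omega(\nu+\rho+\tau-j\alpha)=j\,\omega(\alpha)\,a_t .
\]
If $j \neq 0$ this generates $\fp R_\fp$, which proves the claim. In particular, the projection to any $\Waff$-orbit preserves each $N_\fp$, hence preserves $N$. We obtain a decomposition $\cO^\Delta=\bigoplus_\lambda \cO_\lambda^\Delta$ and functors $\bbV : \cO^\Delta_\lambda \to \Lat_{I_\lambda}$.

\emph{Step 2: flags and exact sequences.} An extension of $\Delta_A(\nu)$ by $\Delta_A(\nu')$ splits unless $\nu'$ is above $\nu$ in the dominance order. Fix a total order on $\bbX$ refining dominance; it is admissible on each orbit. Then each $N \in \cO^\Delta(A)$ has a functorial filtration with subquotients $\Delta_A(\nu) \otimes_A E_\nu$, where $E_\nu$ is free and
\[
E_\nu=(N/\fn^-N)_\nu=\gr_\nu\bbV N .
\]
So $\bbV N$ has a flag. The functor $N \mapsto N/\fn^-N$ is exact on $\cO^\Delta(A)$, so $\bbV$ preserves and reflects exactness of three-term complexes. Likewise, a morphism is surjective if and only if it is surjective on each $E_\nu$. In that case its kernel has a Verma flag.

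\emph{Step 3: full faithfulness.} Let $N,N' \in \cO^\Delta(A)$, and let $g : \bbV N \to \bbV N'$ respect the decompositions. By Lemma~\ref{lem:generic}, $g=\bbV f$ for a unique morphism $f$ over $Q$. Choose a nonzero $a \in A$, with as few prime factors as possible, such that $af(N) \subset N'$. Suppose that a prime $x$ divides $a$. Then $\bbV(af)$ vanishes modulo $x$. By Lemma~\ref{lem:faithful} for the fraction field of $A/(x)$, so does $af$. This contradicts the choice of $a$, so $a$ is a unit.

\emph{Step 4: essential surjectivity over $A=R_\fp$.} By~\eqref{eqn:local} we only need to obtain $\cZ_A(\{\nu,t \bullet \nu\})$, for $\fp=(a_t)$ and $t \bullet \nu<\nu$. The residue field $\kappa$ of $A$ has characteristic $0$, and the integer $j$ of Step 1 is positive. Verma's theorem~\cite[\S 4.6]{humphreys} gives an embedding $\Delta_\kappa(t \bullet \nu) \subset \Delta_\kappa(\nu)$. The fiber product $\Delta_A(\nu) \times_{\Delta_\kappa(\nu)} \Delta_A(t \bullet \nu)$ is a nonsplit extension of the two Verma modules. By Step 3 its image under $\bbV$ is indecomposable, so it is the required module.

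\emph{Step 5: a freeness property.} Let $P=P^m_{\nu'}$, and let $\nu$ satisfy $\langle \nu,2\rho^\vee \rangle \leq m$. For a lattice $M$, denote by $M^{[\nu]}$ its image in $M^\nu$. We claim that $(\bbV P)^{[\nu]}$ is free.

By~\eqref{eqn:projective}, $\Hom(P,\Delta(\nu))$ has a basis $f_1,\dots,f_k$ which remains a basis after any base change. Over $Q$, the map $(\bbV f_i)_i : \bbV P \to R^k$ is therefore the projection to the $\nu$-component. Over the residue field $\mathbb{F}_p$ of $R$, the forms $\bbV f_i$ are linearly independent by Lemma~\ref{lem:faithful}. So this map is surjective, and $(\bbV P)^{[\nu]} \cong R^k$.

\emph{Step 6: essential surjectivity over $R$.} Let $M \in \Lat^\Delta_{I_\lambda}$. Refine its flag to $0=M_0 \subset \dots \subset M_n=M$ with $M_i/M_{i-1}=R_{\nu_i}$. Take $P=P_{\nu_n}^m$ with $m$ large. We claim that the natural map $\bbV P \to R_{\nu_n}$ lifts to $M$.

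Suppose that it has been lifted to $M/M_i$. Pulling back $M/M_{i-1}$ gives an extension of $R$-modules, compatible with the decompositions,
\[
0 \to R_\nu \to \widetilde M \to \bbV P \to 0, \qquad \nu=\nu_i .
\]
It splits at each $\fp$. Indeed, by Steps 2--4 the map $(M/M_{i-1})_\fp \to (M/M_i)_\fp$ comes from a surjection in $\cO^{\leq m}(R_\fp)$, and $P_\fp$ is projective there. The kernel of $\widetilde M^{[\nu]} \to (\bbV P)^{[\nu]}$ is thus a submodule of $Q \otimes_R R_\nu$ which contains $R_\nu$ and agrees with it at each $\fp$. So it equals $R_\nu$. By Step 5 it is a direct summand, which gives a retraction $\widetilde M \to \widetilde M^{[\nu]} \to R_\nu$. The extension splits, and the claim follows.

By induction on $n$ we have $M_{n-1} \cong \bbV N'$ with $N' \in \cO^\Delta$. Let $P'$ be the kernel of $P \to \Delta(\nu_n)$. Our lift restricts to a map $\bbV P' \to \bbV N'$, which comes from a morphism $P' \to N'$ by Step 3. The pushout $N$ of $P$ along this morphism is an extension of $\Delta(\nu_n)$ by $N'$, and $\bbV N \cong M$. \qed

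\subsection{Blocks}\label{ss:blocks}

Every object of $\cO$ has a presentation by projective objects of some $\cO^{\leq m}$, and these have Verma flags. So the decomposition of Step 1 extends to a decomposition $\cO=\bigoplus_\lambda \cO_\lambda$. A simple $G$-module of highest weight $\nu$ receives a nonzero map from $\Delta(\nu)$. Hence $\Rep(G) \cap \cO_\lambda$ is the usual block $\Rep_\lambda(G)$, consisting of the modules whose simple subquotients have highest weights in $\Waff \bullet \lambda$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Translation functors}\label{sec:translation}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section we compute the translation functors in terms of lattices.

\subsection{Statement}\label{ss:translation}

Let $\lambda,\mu \in \oC$, and set $I=I_\lambda$, $J=I_\mu$ and $K=I \cap J$. Let $V$ be the Weyl module over $\Zp$ with extremal weight $\mu-\lambda$. For $N \in \cO_\lambda$, we define $T_\lambda^\mu N$ as the component of $V \otimes N$ in $\cO_\mu$. This functor is exact, and it preserves Verma flags because $V \otimes \sfI(E)=\sfI(V \otimes E)$. Over a field, the same formula gives the usual translation functor~\cite[\S II.7.6]{jantzen}.

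\begin{prop}\label{prop:translation}
On $\cO_\lambda^\Delta$ there is an isomorphism of functors
\[
\Theta_{(I,K,J)} \circ \bbV \simto \bbV \circ T_\lambda^\mu .
\]
\end{prop}

The isomorphism will be defined by a generator $v_-$ of the lowest weight space of $V$. We first compute its matrix entries.

\subsection{A matrix coefficient}

For a linear form $\xi$ on $\ft$ with values in a field containing $\Qp$, let $\Delta\langle\xi\rangle$ be the ordinary Verma module, with generator $1_\xi$. Let $\phi$ be the linear form $u1_\xi \mapsto \psi(u)$ on it, where $u \in \cU\fn^-$. Let $\eta$ be an extremal weight of $V$, and let $v_\eta$ generate $V_\eta$ over $\Zp$.

Morphisms $V \otimes \Delta\langle\xi\rangle \to \Delta\langle\xi+\eta\rangle$ correspond to singular vectors of weight $\xi$ in $V^* \otimes \Delta\langle\xi+\eta\rangle$. They are thus the solutions of a finite linear system depending polynomially on $\xi$. By Lemma~\ref{lem:generic}, for $\xi$ outside a hypersurface there is a unique such morphism $\pr_\eta$ sending $v_\eta \otimes 1_\xi$ to $1_{\xi+\eta}$, and it depends rationally on $\xi$. Set
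\[
\beta_\eta(\xi)=\phi\bigl(\pr_\eta(v_- \otimes 1_\xi)\bigr).
\]

\begin{lem}\label{lem:coefficient}
Up to a factor in $\Zp^\times$ we have
\[
\beta_\eta(\xi)^{-1}=\prod_{\alpha>0} \ \prod_{0 \leq j<\langle \eta,\alpha^\vee \rangle} \bigl( \langle \xi+\rho,\alpha^\vee \rangle+j \bigr).
\]
\end{lem}

\begin{proof}
We restrict to Verma submodules, as in the construction of the dynamical Weyl group~\cite{ev}. The claim is clear if $\eta$ is the lowest weight. Otherwise choose a simple root $\alpha$ with $m=\langle \eta,\alpha^\vee \rangle>0$, and write $s=s_\alpha$ and $f=f_\alpha$. We may take $v_{s\eta}=f^mv_\eta/m!$. Since $s$ permutes the positive roots other than $\alpha$, it suffices by induction to prove that
\begin{equation}\label{eqn:recursion}
\beta_\eta(\xi)=\frac{\beta_{s\eta}(s \bullet \xi)}{n(n+1) \cdots (n+m-1)}, \qquad \text{where } n=\langle \xi+\rho,\alpha^\vee \rangle .
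\end{equation}
Both sides are rational functions. So we may assume that $n$ is a large positive integer and that $\xi$ is otherwise generic.

The vectors $1'=f^n1_\xi$ and $1''=f^{n+m}1_{\xi+\eta}$ generate submodules $\Delta'=\Delta\langle s \bullet \xi\rangle$ and $\Delta''=\Delta\langle s \bullet \xi+s\eta\rangle$. Since $\psi(f)=1$, the forms $\phi$ restrict to the forms $\phi$ of these submodules. The module $V^* \otimes (\Delta\langle\xi+\eta\rangle/\Delta'')$ is locally finite for the copy of $\mathfrak{sl}_2$ attached to $\alpha$. So it has no singular vector of weight $s \bullet \xi$, and $\pr_\eta$ maps $V \otimes \Delta'$ into $\Delta''$. Now $\pr_\eta$ sends the vector
\[
f^{n+m}(v_\eta \otimes 1_\xi)=\sum_{k=0}^m \binom{n+m}{k} f^kv_\eta \otimes f^{m-k}1'
\]
to $1''$. Modulo $f \cdot (V \otimes \Delta')$, this vector equals
\[
\sum_{k=0}^m (-1)^{m-k}\binom{n+m}{k} f^mv_\eta \otimes 1'=n(n+1) \cdots (n+m-1)\, v_{s\eta} \otimes 1' .
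\]
As $1''$ has the highest weight of $\Delta''$, the latter vector is also sent to $1''$. So the restriction of $\pr_\eta$ to $V \otimes \Delta'$ is $\pr_{s\eta}$ divided by $n(n+1) \cdots (n+m-1)$. Finally $fv_-=0$, so $\beta_\eta(\xi)=\phi(\pr_\eta(v_- \otimes 1'))$. This proves~\eqref{eqn:recursion}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:translation}}

We view $\cF_K$ as the set of pairs $c=(\nu,\nu')=(w \bullet \lambda,w \bullet \mu)$, and denote by $\pi : \cF_K \to \cF_I$ the projection. By~\cite[Lemma~II.7.7]{jantzen}, the Verma flag of $T_\lambda^\mu\Delta(\nu)$ consists of the $\Delta(\nu')$ with $(\nu,\nu') \in \cF_K$. Each occurs once, and $\nu'-\nu$ is an extremal weight of $V$. So for $N \in \cO_\lambda^\Delta$, the decompositions of $N$ and of $T_\lambda^\mu N$ over $Q$ combine into a decomposition of $Q \otimes_R \bbV T_\lambda^\mu N$ indexed by $\cF_K$.

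We claim that this makes $\bbV T_\lambda^\mu N$ a lattice on $\cF_K$. By Step 1 of~\S\ref{ss:proof-localization}, its localization at $\fp$ is stable under both $\cZ_{R_\fp}(\cF_I)$ and $\cZ_{R_\fp}(\cF_J)$. This settles the primes not of the form $(a_t)$. Let $\fp=(a_t)$ and $c=(\nu,\nu') \in \cF_K$. The two entries of an element of $\cF_K$ lie in the closure of one alcove, so they are never strictly separated by the hyperplane of $t$. Hence
\[
\cF_K \cap \bigl( \{\nu,t \bullet \nu\} \times \{\nu',t \bullet \nu'\} \bigr)=\{c,tc\}.
\]
So the localization splits along the $\fp$-classes of $\cF_K$. On each class one of the two projections is injective, and the claim follows.

The map $x \mapsto v_- \otimes x$ from $N$ to $V \otimes N$ commutes with $\fn^-$. It induces a natural $\cZ_I$-linear map $\bbV N \to \bbV T_\lambda^\mu N$, hence a morphism
\[
\iota_N : \pi^*\bbV N \to \bbV T_\lambda^\mu N
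\]
of lattices on $\cF_K$. It remains to show that $\iota_N$ is bijective. Both sides are exact in $N$ as $R$-modules, so we may assume that $N=\Delta(\nu)$.

The source then has the basis $(\zeta_c)$ of Lemma~\ref{lem:basis}(1). Let $c=(\nu,\nu')$ and $\eta=\nu'-\nu$. The form $\phi \circ \pr_\eta$ identifies $\gr_{\nu'}\bbV T_\lambda^\mu\Delta(\nu)$ with $R$, and the class of $\iota_N(\zeta_c)$ there is $\epsilon(c)\beta_\eta(\nu+\tau)$. We must show that this is a unit.

By Lemma~\ref{lem:coefficient}, $\beta_\eta(\nu+\tau)^{-1}$ is a unit times the product of the elements $h_\alpha+k$, for $\alpha>0$ and
\[
\langle \nu+\rho,\alpha^\vee \rangle \leq k<\langle \nu'+\rho,\alpha^\vee \rangle .
\]
Such a factor is a unit unless $p$ divides $k$. No reflection hyperplane strictly separates $\nu$ from $\nu'$, so in that case $k=\langle \nu+\rho,\alpha^\vee \rangle$. The factors that are not units are therefore exactly the $a_t$ which vanish at $\nu$ and are positive at $\nu'$. Their product is $\epsilon(c)$. \qed

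%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Hecke action on the blocks}\label{sec:action}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section we extend the action of $\sfH$ from lattices to $\cO$, and prove that it preserves $G$-modules. We identify $\cO_\lambda^\Delta$ with $\Lat^\Delta_{I_\lambda}$ by means of $\bbV$.

\subsection{Action on category \texorpdfstring{$\cO$}{O}}

\begin{prop}\label{prop:action-O}
The action of $\sfH$ on the categories $\cO^\Delta_\lambda$ extends to an action on the categories $\cO_\lambda$ by exact $R$-linear functors. The word $(I_\lambda,I_\lambda \cap I_\mu,I_\mu)$ acts by $T_\lambda^\mu$.
\end{prop}

\begin{proof}
Every object of $\cO_\lambda$ is a quotient of an object of $\cO_\lambda^\Delta$. So $D^-(\cO_\lambda)$ is the quotient of $K^-(\cO_\lambda^\Delta)$ by the acyclic complexes. By Step 2 of~\S\ref{ss:proof-localization}, such complexes are spliced from exact sequences in $\cO_\lambda^\Delta$. By Lemma~\ref{lem:flags} the functors $\Theta_\bI$ preserve them. Hence $\sfH$ acts on the derived categories, by right t-exact functors.

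Each of these functors has a right t-exact left adjoint, given by the reversed word. So it is t-exact, and we can restrict the action to the hearts. The last claim follows from Proposition~\ref{prop:translation} and the exactness of $T_\lambda^\mu$.
\end{proof}

\subsection{Special lattices}\label{ss:special}

Let $\alpha$ be a simple root. Let $P_\alpha \supset B$ be the associated minimal parabolic subgroup, and $L \supset T$ its Levi factor. All of the above applies to $L$, with the same $R$ and $\rho$. The affine Weyl group of $L$ is an infinite dihedral subgroup $W_\alpha \subset \Waff$.

A \emph{string} is a $W_\alpha$-orbit $\Sigma \subset \cF_I$. Sending a facet to the facet of $L$ that contains it identifies $\Sigma$ with one of the sets $\cF_{I'}$ for $L$. A reflection relating two distinct points of $\Sigma$ belongs to $W_\alpha$. So lattices supported on $\Sigma$ are the same as lattices for $L$, with the same notion of flag. If $I \subset J$, the restriction $\pi_\Sigma : \Sigma \to \pi(\Sigma)$ of $\pi$ is one of the projections for $L$, possibly the identity.

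We call a lattice supported on a string \emph{special} if, as a lattice for $L$, it is isomorphic to $\Theta_{\bI'}R_o$ for a word $\bI'$ of $L$ starting at $\{s_\alpha\}$. Let $\sfK_I \subset \Lat_I^\Delta$ be the closure under extensions of the class of special lattices, for all simple roots $\alpha$.

\begin{lem}\label{lem:special}
For $I \subset J$ we have $\pi_*\sfK_I \subset \sfK_J$ and $\pi^*\sfK_J \subset \sfK_I$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:flags} it suffices to consider a special lattice $M$. The case of $\pi_*$ is clear, since $\pi_*M=(\pi_\Sigma)_*M$ if $M$ is supported on $\Sigma$.

For $\pi^*$, choose a linear form on $\bbX \otimes \mathbb{R}$ that vanishes on $\alpha$ and is positive on the other positive roots. It yields an admissible order on $\cF_I$ in which strings are intervals. So $\pi^*M$ is an iterated extension of subquotients $M_\Sigma$, one for each string $\Sigma$ over the string carrying $M$. Let $\epsilon'(c)$ be the product of the factors $a_t$ of $\epsilon(c)$ with $t \notin W_\alpha$. We claim that
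\[
M_\Sigma=\epsilon' \cdot \pi_\Sigma^*M \qquad \text{inside } \bigoplus_{c \in \Sigma} M^{\pi(c)} .
\]
This will show that $M_\Sigma \cong \pi_\Sigma^*M$ is special. Both sides are free, so we may localize at $\fp$.

Suppose that $\fp=(a_t)$ with $t \in W_\alpha$. Each $\fp$-class then lies in a string, so $(M_\Sigma)_\fp=(\pi_\Sigma^*M)_\fp$. Since $s_\alpha$ permutes the positive roots other than $\alpha$, we have $\epsilon'(tc)=t(\epsilon'(c)) \equiv \epsilon'(c)$ modulo $a_t$. So $\epsilon'$ is a unit of $\cZ_{R_\fp}(\Sigma)$, and the claim holds at $\fp$.

For any other $\fp$, no two points of $\Sigma$ lie in the same $\fp$-class. At $\fp$, both sides are then the direct sums of their pieces $\gr_c$. By Lemma~\ref{lem:flags}(2) for $G$ and for $L$, these pieces equal $\epsilon(c)\gr_{\pi(c)}M$ on both sides.
\end{proof}

\subsection{A characterization of \texorpdfstring{$G$}{G}-modules}

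Let $Y$ be the Weyl module of $L$ with highest weight $\rho$. It has rank $2$. We regard $L$-modules as $P_\alpha$-modules by inflation.

\begin{lem}\label{lem:special-modules}
\begin{enumerate}
\item Every special object of $\cO^\Delta_\lambda$ is a direct summand of $\sfI(E \otimes (-\rho))$ for some $L$-module $E$, free of finite rank over $\Zp$.
\item For $n \geq 0$ and a character $\chi$ of $L$, the module $\sfI(Y^{\otimes n} \otimes (\chi-\rho))$ is a direct sum of special objects.
\end{enumerate}
\end{lem}

\begin{proof}
Parabolic induction $\cU\fg \otimes_{\cU\mathrm{Lie}(P_\alpha)} (-)$, from the category $\cO^\Delta$ of $L$ to that of $G$, commutes with $\sfI$ and with $\bbV$. So we may assume that $G=L$.

(1) The three faces of the fundamental alcove contain the weights $-\rho$, $0$ and $(p-1)\rho$ respectively. By Proposition~\ref{prop:translation}, a special object is therefore obtained from $\Delta(-\rho)$ by a sequence of translation functors. So it is a direct summand of some $E \otimes \Delta(-\rho)=\sfI(E \otimes (-\rho))$.

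(2) Let $\lambda \in \oC$. If $\lambda$ is regular, then $\lambda+\rho$ and $\lambda+\rho-\alpha$ both lie in $\oC$. Otherwise they are conjugate and one of them lies in $\oC$. In both cases, $Y \otimes (-)$ is a direct sum of translation functors on $\cO_\lambda$. The module $\Delta(\chi-\rho)$ is special, so the claim follows from Proposition~\ref{prop:translation}.
\end{proof}

\begin{prop}\label{prop:criterion}
Let $N \in \cO_\lambda$. If $N$ belongs to $\Rep(G)$, then
\begin{equation}\label{eqn:orthogonal}
\Ext^i_\cO(M,N)=0 \qquad \text{for all $i \geq 0$ and all $M \in \sfK_{I_\lambda}$.}
\end{equation}
The converse holds if $N$ has no $p$-torsion and is killed by the ideal $\ft R$ of $R$.
\end{prop}

\begin{proof}
For a simple root $\alpha$, set $X_\alpha=R\Ind_B^{P_\alpha}(N \otimes \rho)$. If $\mathscr{N}$ is the sheaf on $P_\alpha/B=\mathbb{P}^1$ associated with the $B$-module $N$, then $X_\alpha=R\Gamma(\mathscr{N}(-1))$. By~\eqref{eqn:Ext} and Frobenius reciprocity, for any $L$-module $E$ of finite type we have
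\[
R\Hom_\cO\bigl(\sfI(E \otimes (-\rho)),N\bigr)=R\Hom_{P_\alpha}(E,X_\alpha).
\]
If $N$ is a $G$-module, then $\mathscr{N} \cong N \otimes \mathscr{O}$ and $X_\alpha=0$. So~\eqref{eqn:orthogonal} follows from Lemma~\ref{lem:special-modules}(1).

Conversely, assume~\eqref{eqn:orthogonal}. By Lemma~\ref{lem:special-modules}(2), $R\Hom_{P_\alpha}(E,X_\alpha)$ vanishes for $E=Y^{\otimes n} \otimes \chi$. This module has a Weyl filtration in which the top weight $n\rho+\chi$ occurs once. By induction on $n$, the vanishing holds for all Weyl modules of $L$. Any nonzero $P_\alpha$-module contains a $B$-eigenvector, hence receives a nonzero map from such a Weyl module. Applying this to the lowest cohomology module of $X_\alpha$, we find that $X_\alpha=0$.

Beilinson's triangle
\[
\mathscr{O}(-1) \otimes R\Gamma(\mathscr{N}(-1)) \to \mathscr{O} \otimes R\Gamma(\mathscr{N}) \to \mathscr{N}
\]
now shows that the evaluation map $\Ind_B^{P_\alpha}N \to N$ is an isomorphism, for every simple $\alpha$. We continue as in~\cite{cps}. A Bott--Samelson resolution of $G/B$ is proper and birational, $G/B$ is normal, and $N$ is flat over $\Zp$. So $\Ind_B^GN$ is obtained from $N$ by applying the functors $\Ind_B^{P_\alpha}$ along a reduced expression of the longest element of $W$. Hence $\Ind_B^GN \simto N$, and the action of $B$ extends to $G$.

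We now have two maps $\fg \otimes N \to N$, namely the given action and the differential of the $G$-action. Both are $B$-equivariant, hence $G$-equivariant. They agree on $\fb \otimes N$ because $\tau$ acts by zero. Conjugating by the longest element of $W$, we see that they agree everywhere. Finally, the weights of $N$ are bounded above and stable under $W$, so there are finitely many. Each weight space is finite over $R/\ft R=\Zp$. Thus $N \in \Rep(G)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{ss:proof-main}

Let $\bI$ be a word from $I_\lambda$ to $I_\mu$. Let $F : \cO_\lambda \to \cO_\mu$ be the functor given by Proposition~\ref{prop:action-O}, and let $F'$ be its biadjoint.

Let $V \in \Rep_\lambda(G)$ be torsion free. Since $F$ is exact and $R$-linear, $FV$ has no $p$-torsion and is killed by $\ft R$. For $M \in \sfK_{I_\mu}$, Lemma~\ref{lem:special} and Proposition~\ref{prop:criterion} give
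\[
\Ext^i_\cO(M,FV)=\Ext^i_\cO(F'M,V)=0 .
\]
By the converse in Proposition~\ref{prop:criterion}, $FV$ is a $G$-module. Every object of $\Rep_\lambda(G)$ is the cokernel of a morphism between torsion free objects. So $F$ maps $\Rep_\lambda(G)$ to $\Rep_\mu(G)$. This gives the action for $\bk=\Zp$, together with property (1).

We now prove (2). For $\nu$ dominant, let $\sfM(\nu)$ and $\sfN(\nu)$ be the Weyl module and the dual Weyl module with highest weight $\nu$. By~\eqref{eqn:Ext} and Kempf's vanishing theorem, $\Ext^i_\cO(\Delta(\nu),V)=\Ext^i_G(\sfM(\nu),V)$ for all $V \in \Rep(G)$. Using $F'$ we deduce that
\begin{equation}\label{eqn:Weyl}
\Ext^i_G(F\sfM(\nu),\sfN(\nu'))=\Ext^i_\cO(F\Delta(\nu),\sfN(\nu')).
\end{equation}

Call a facet \emph{dominant} if $\langle \xi+\rho,\alpha^\vee \rangle>0$ on it for all simple $\alpha$. If $d$ is dominant, then so is every $c \in \pi^{-1}d$. If $c$ is dominant, then either $\pi(c)$ is dominant or $R_{\pi(c)}$ is special. By Lemma~\ref{lem:special} and induction on the length of $\bI$, the module $F\Delta(\nu)$ is thus an iterated extension of objects of $\sfK_{I_\mu}$ and of Verma modules $\Delta(c_n)$, one for each gallery of dominant facets starting at $\nu$.

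So~\eqref{eqn:Weyl} vanishes for $i>0$. By the cohomological criterion~\cite[\S II.B.9]{jantzen}, $F\sfM(\nu)$ has a Weyl filtration. The multiplicity of $\sfM(\nu')$ in it is the number of galleries of dominant facets of type $\bI$ from $\nu$ to $\nu'$. Applying this to $F'$ and using the same criterion, we see that $F\sfN(\nu)$ has a good filtration. These properties pass to extensions and direct summands, which proves (2).

Finally, let $\bk$ be a field of characteristic $p$. The action extends to ind-objects, that is, to arbitrary $G$-modules in the blocks. A $G_\bk$-module is a $G$-module with a $\Zp$-linear action of $\bk$ by endomorphisms. So we obtain an action on $G_\bk$-modules by exact $\bk$-linear functors, with $F(\bk \otimes V)=\bk \otimes FV$. Every finite-dimensional $G_\bk$-module is a quotient of some $\bk \otimes V$ with $V \in \Rep(G)$, so finite dimension is preserved. Properties (1) and (2) follow from the case of $\Zp$. \qed

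\subsection{Images of generating morphisms}\label{ss:generators}

Assume now that $p \geq h$ and $p \neq 2$, and that $\bk$ is a field. Choose $\lambda \in \oC$ with $I_\lambda=\varnothing$, and for each $s \in \Saff$ a weight $\mu_s \in \oC$ with $I_{\mu_s}=\{s\}$; see~\cite[\S II.6.3]{jantzen}. Let $\DBS$ be the diagrammatic category of~\cite{ew} for the realization $\bk \otimes \ft^*$ used in~\cite{rw,br}.

\begin{cor}\label{cor:principal}
The category $\DBS$ acts on the right on $\Rep_\lambda(G_\bk)$, with $B_s$ acting by $T_{\mu_s}^\lambda T_\lambda^{\mu_s}$. For every $s \in \Saff$, the dot and trivalent morphisms act through the units and counits of a biadjunction between $T_\lambda^{\mu_s}$ and $T^\lambda_{\mu_s}$.
\end{cor}

\begin{proof}
Consider the realization over $\Zp$ on the dual of $\ft \oplus \Zp\delta$, whose roots are the $h_\alpha$ with $\alpha$ simple and the $\delta-h_\beta$ with $\beta^\vee$ a maximal coroot. Its diagrammatic category has a monoidal functor to Bott--Samelson bimodules; see~\cite{ew} and~\cite{abe,abe3}. This functor sends the dot and trivalent morphisms to the adjunction morphisms of the Frobenius extensions with traces $\partial_s$.

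Specialize $\delta$ to $-p$ and complete. The roots become the $b_s$, and $\partial_s(b_s/2)=1$. By Proposition~\ref{prop:bimodules} we obtain a functor to $\sfH(\varnothing,\varnothing)$ sending $B_s$ to the word $(\varnothing,\{s\},\varnothing)$. It sends the dot and trivalent morphisms to those given by~\eqref{eqn:adjunctions}. Now apply Theorem~\ref{thm:main}. Since $\delta$ acts by zero over $\bk$, the action factors through $\DBS$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Harish-Chandra bimodules}\label{sec:HC}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section we assume that the center of $G$ is smooth, which means that
\begin{equation}\label{eqn:torsion}
\Z\Phi \cap p\bbX=p\Z\Phi .
\end{equation}

\subsection{Translation bimodules}\label{ss:bimodules}

Set $\cU=\cU\fg$, $Z=\cU^G$ and $S=\Sym(\ft)$. The universal Verma module $\cM=\cU/\cU\fn$ carries the adjoint action of $B$ and a commuting right action of $S$.

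\begin{lem}\label{lem:HC-map}
Let $E$ be a $G$-module which is free of finite rank over $\Zp$.
\begin{enumerate}
\item The map $(E \otimes \cU)^G \to (E \otimes \cM)^B$ is injective, and its cokernel has no $p$-torsion.
\item The map $(E \otimes \cU)^G \otimes_Z S \to (E \otimes \cM)^B$ is bijective after inverting $p$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $x \in (E \otimes \cU)^G$ be nonzero modulo $p$. The symbol of its reduction is a nonzero equivariant polynomial map $\fg^* \to E$ over $\overline{\mathbb{F}}_p$. The $h_\alpha$ are nonzero modulo $p$, and the map $G \times \ft^* \to \fg^*$ is smooth where none of them vanishes. So $G \cdot \ft^*$ is dense, and the symbol does not vanish on $\ft^*$. Hence the image of $x$ in $E \otimes \cM$ is nonzero modulo $p$.

(2) This is classical. Invert $p$. By Kostant's theorems~\cite[\S\S 8.2--8.3]{dixmier}, the source is free over $S$ of rank $\dim E_0$. By Duflo's theorem on annihilators of Verma modules~\cite[8.4.3]{dixmier}, its map to the free module $(E \otimes \cM)_0$ is injective on every fiber. So its image is a direct summand. The target contains this image, and has the same rank by Lemma~\ref{lem:generic}.
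\end{proof}

By (1) and the Harish-Chandra isomorphism, $Z=S^{(W,\bullet)}$ and each $(E \otimes \cU)^G$ is finite over $Z$. The algebra $Z$ acts on $\Delta(\nu)$ through the map $\chi_\nu : Z \to R$ given by $z \mapsto z(\nu+\tau)$. These maps are pairwise distinct, and
\begin{equation}\label{eqn:chi}
\chi_{w \bullet \nu}=w \circ \chi_\nu \qquad \text{for } w \in \Waff .
\end{equation}

For $\lambda \in \oC$, let $\widehat Z_\lambda$ be the completion of $Z$ at the preimage under $\chi_\lambda$ of the maximal ideal of $R$. Set $\widehat\cU_\lambda=\cU \otimes_Z \widehat Z_\lambda$. This algebra acts on all objects of $\cO_\lambda$, since their weight spaces are finite over the complete ring $R$. The ring $S \otimes_Z \widehat Z_\lambda$ is a product of copies of $R$, indexed by the image of $W \bullet \lambda$ in $\bbX/p\bbX$. By~\eqref{eqn:torsion}, the stabilizer of $\lambda+p\bbX$ in $W$ is the image of $W_{I_\lambda}$. Taking invariants, we find that
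\begin{equation}\label{eqn:completion}
\chi_\lambda : \widehat Z_\lambda \simto R^{I_\lambda}.
\end{equation}

For $G$-modules $V,V'$ free of finite rank, $V \otimes \widehat\cU_\lambda$ is a $G$-equivariant $(\cU,\widehat\cU_\lambda)$-bimodule, with the diagonal left action. Morphisms of equivariant bimodules are given by
\begin{equation}\label{eqn:Hom-HC}
\Hom(V \otimes \widehat\cU_\lambda,V' \otimes \widehat\cU_\lambda)=(V^* \otimes V' \otimes \cU)^G \otimes_Z \widehat Z_\lambda .
\end{equation}
This is a finite $\widehat Z_\lambda$-module. So $V \otimes \widehat\cU_\lambda$ splits according to the maximal ideals of the copy of $Z$ acting on the left.

For $V$ as in~\S\ref{ss:translation}, let $\sfP^{\mu,\lambda}$ be the summand attached to $\mu$. It is a $(\widehat\cU_\mu,\widehat\cU_\lambda)$-bimodule, and is the analogue over $\Zp$ of the translation bimodule of~\cite{br}. For $N \in \cO_\lambda$, the weights of $V \otimes N$ lie in $\mu+\Z\Phi$. By~\eqref{eqn:torsion}, this coset meets $W \bullet \mu+p\bbX$ exactly in $\Waff \bullet \mu$. Hence $\sfP^{\mu,\lambda} \otimes_{\widehat\cU_\lambda} N=T_\lambda^\mu N$. We set
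\[
\sfP_{\ula}=\sfP^{\lambda_n,\lambda_{n-1}} \otimes_{\widehat\cU_{\lambda_{n-1}}} \cdots \otimes_{\widehat\cU_{\lambda_1}} \sfP^{\lambda_1,\lambda_0}.
\]
This is a direct summand of a bimodule $V_n \otimes \dots \otimes V_1 \otimes \widehat\cU_{\lambda_0}$.

\subsection{Proof of Theorem~\ref{thm:HC}}

Write $\lambda=\lambda_0$, $\bI=\bI(\ula)$ and $\bJ=\bI(\umu)$, and set $H=\Hom(\sfP_{\ula},\sfP_{\umu})$. By Proposition~\ref{prop:translation}, an element $f \in H$ induces a natural transformation $\Theta_\bI \to \Theta_\bJ$ on $\Lat^\Delta_{I_\lambda}$, with some kernel $\theta_f$. This construction is compatible with both compositions. We show that $f \mapsto \theta_f$ is a bijection onto $\Hom_\sfH(\bI,\bJ)$.

\emph{The kernel $\theta_f$ is equivariant.} We use the following theorem of Kostant~\cite{kostant}, in the form given by Skryabin~\cite{skryabin}. Let $X$ be a right $\cU[1/p]$-module on which the elements $x-\psi(x)$, for $x \in \fn^-$, act locally nilpotently, and let $\Wh(X)$ be their common kernel. Then $\Wh(X) \otimes_Z \bbV\cU \simto X$.

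This applies to $X=\bbV\sfP_{\ula}[1/p]$, because the adjoint action of $\fn^-$ on $\sfP_{\ula}$ is locally nilpotent. For $\nu \in \Waff \bullet \lambda$ we obtain
\[
(\Theta_\bI R_\nu)[1/p] \cong X \otimes_{\widehat\cU_\lambda} \Delta(\nu)=\Wh(X) \otimes_{\widehat Z_\lambda,\chi_\nu} R .
\]
By~\eqref{eqn:chi}, each $w \in \Waff$ defines a semilinear map $1 \otimes w$ from this module to the one attached to $w \bullet \nu$. These maps commute with all morphisms of bimodules.

In particular, they commute with the $n+1$ copies of $Z$ acting on $\sfP_{\ula}$. Over $Q$, the joint eigenspaces of these copies are the lines attached to the galleries. So $1 \otimes w$ sends the line of $\gamma$ to that of $w\gamma$. Moreover, by construction of the maps $\iota_N$, the constant function $1$ on galleries corresponds to $y \otimes 1$, where $y \in \Wh(X)$ is the image of $v_- \otimes \dots \otimes v_- \otimes 1$. So $1 \otimes w$ preserves this function. It is therefore the action of $w$ defined in~\S\ref{ss:H}. The same holds for $\umu$, so $\theta_f$ is equivariant. By Lemma~\ref{lem:evaluation} it belongs to $\Hom_\sfH(\bI,\bJ)$.

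\emph{Bijectivity.} Set $H_\nu=\Hom(\Theta_\bI R_\nu,\Theta_\bJ R_\nu)$. By Theorem~\ref{thm:localization} this can be computed in $\cO$, where
\[
\Hom_\cO(V \otimes \Delta(\nu),V' \otimes \Delta(\nu))=(V^* \otimes V' \otimes \cM)^B \otimes_S R
\]
for the map $S \to R$ defined by $\nu+\tau$. We apply the flat base change $Z \to \widehat Z_\lambda$ to Lemma~\ref{lem:HC-map}, use~\eqref{eqn:Hom-HC}, and pass to direct summands. This gives two facts.
\begin{enumerate}
\item[(a)] The map $H \to \prod_\nu H_\nu$ is injective and its cokernel has no $p$-torsion. Here $\nu$ runs over representatives of $W \bullet \lambda$ modulo $p\bbX$.
\item[(b)] We have $H_\lambda[1/p]=H \otimes_{\widehat Z_\lambda} R[1/p]$.
\end{enumerate}

Injectivity follows from (a). By the equivariance just proved, $W_{I_\lambda}$ acts in (b) through the factor $R[1/p]$. By averaging and~\eqref{eqn:completion}, its invariants are $H[1/p]$. Now let $\theta \in \Hom_\sfH(\bI,\bJ)$. By Lemma~\ref{lem:evaluation} we have $p^k\theta=\theta_f$ for some $k \geq 0$ and $f \in H$. By (a), $f$ is divisible by $p^k$ in $H$. This proves surjectivity. \qed

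\begin{rmk}
Take $G$ semisimple and $p>h$, so that~\eqref{eqn:torsion} holds. Combining Theorem~\ref{thm:HC} with the functor to $\sfH$ constructed in~\S\ref{ss:generators}, we obtain a version over $\Zp$ of~\cite[Theorem~6.3]{br}, in which $B_s$ is sent to $\sfP^{\lambda,\mu_s} \otimes_{\widehat\cU_{\mu_s}} \sfP^{\mu_s,\lambda}$.
\end{rmk}

\appendix

\section{Index of notation}\label{sec:index}

\noindent
$R$, $Q$, $a_t$, $b_s$, $\fp$, $\cF_I$, $o$: base ring, affine roots and facets, \S\ref{ss:notation}.

\noindent
$\cZ_A(\Omega)$, $\cZ_I$, $\eu(c)$, $\epsilon(c)$: structure algebras and products of roots, \S\ref{ss:structure}.

\noindent
$\Lat_I$, $R_c$, $\pi_*$, $\pi^*$: lattices and functors between them, \S\ref{ss:lattices}.

\noindent
$\Theta_\bI$, $\sfH$: functor attached to a word, Hecke $2$-category, \S\ref{ss:H}.

\noindent
$\gr_c$, $\Lat_I^\Delta$: lattices with a flag, \S\ref{ss:flags}.

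\noindent
$\tau$, $\cO$, $\cO^\Delta$, $\sfI$, $\Delta(\nu)$, $P_\nu^m$: deformed $(\fg,B)$-modules, \S\ref{ss:O}.

\noindent
$\psi$, $\bbV$: Whittaker character and coinvariants, \S\ref{ss:V}.

\noindent
$\sfK_I$: extensions of special lattices, \S\ref{ss:special}.

\noindent
$\widehat\cU_\lambda$, $\sfP^{\mu,\lambda}$, $\sfP_{\ula}$: completed enveloping algebra, translation bimodules, \S\ref{ss:bimodules}.

\end{document}
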